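\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Op}{\operatorname{Op}_\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\M}{\mathsf M}
\newcommand{\Ss}{\mathsf S}
\newcommand{\V}{\mathsf V}
\newcommand{\W}{\mathsf W}
\newcommand{\T}{\mathsf T}
\newcommand{\G}{\mathfrak S}
\newcommand{\h}{\mathfrak h}
\newcommand{\Lb}{\mathcal L}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\title{On the Boltzmann--Grad Limit of a Quantum Gas at Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

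\begin{document}
\maketitle

\begin{abstract}
We derive the linearized Boltzmann equation, with the exact two-body quantum cross section, from the many-body Schr\"odinger equation at low density. The gas is three-dimensional, obeys Bose, Fermi, or Maxwell--Boltzmann statistics, and has a fixed smooth repulsive pair potential of arbitrary strength. In the Gibbs state of density approximately $\e$, the covariance of the Wigner fluctuation field converges on the space-time scale $\e^{-1}$ to the solution of the kinetic equation, for every finite kinetic time. Nothing is assumed about the evolved correlations. We center the BBGKY hierarchy at equilibrium and use a Morawetz inequality to show that the time-integrated collision norms of its levels satisfy
\[
Y_n^2\le C_n(1+Y_{n+1}),
\]
which bounds all of them uniformly in $\e$. We then test the hierarchy against damped observables in which each level is fed by the dissipation of the preceding one. Geometric weights with a moving radius control the high levels. The convergence is obtained without a rate, and the nonlinear equation is not derived.
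\end{abstract}

\tableofcontents

\section{Introduction}

We consider a dilute gas of quantum particles in three dimensions, with $n$-body Hamiltonian
\begin{equation}\label{eq:H}
H_n=H_n^0+\sum_{i<k}V_{ik},\qquad H_n^0=\frac12\sum_{j=1}^np_j^2,\qquad p_j=-i\nabla_{x_j},\qquad V_{ik}=V(x_i-x_k).
\end{equation}
The potential and the temperature are fixed, and the density $\e$ tends to zero. The mean free path is then of order $\e^{-1}$, while the thermal wavelength stays comparable to the range of $V$. Collisions are therefore rare, but each one is a fully quantum event. The accepted description of this regime goes back to Uehling and Uhlenbeck \cite{UU}. It is Boltzmann's equation with the cross section of the two-body Schr\"odinger operator, and transport coefficients are computed from its linearization at the Maxwellian $\mu(p)=(2\pi)^{-3/2}e^{-|p|^2/2}$.

\emph{Does this linearized equation follow from the many-body Schr\"odinger dynamics, and for how many mean free times?}

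For classical hard spheres the answer is known. After Lanford's theorem \cite{Lanford}, van Beijeren, Lanford, Lebowitz, and Spohn \cite{BLLS} obtained the equilibrium covariance for short kinetic times. Bodineau, Gallagher, Saint-Raymond, and Simonella \cite{BGSS} reached all kinetic times, and Deng, Hani, and Ma \cite{DHM} derived the nonlinear equation for as long as its solution is regular. These proofs follow particle trajectories.

In the quantum problem one has only the hierarchy of reduced density matrices,
\begin{equation}\label{eq:BBGKY}
i\partial_tF_n=[H_n,F_n]+\sum_{j=1}^n\tr_*[V_{j*},F_{n+1}],\qquad *=n+1.
\end{equation}
Benedetto, Castella, Esposito, and Pulvirenti \cite{BCEP} identified the low-density limit of a subseries of its Duhamel expansion, for small potentials and short times. Complete low-density derivations concern a noninteracting background: D\"umcke \cite{Dumcke} treats a finite-level system in an ideal gas, and Eng and Erd\H os \cite{EE} treat a particle among fixed scatterers. Other work addresses weak coupling, where only the Born cross section appears. It includes the program of Lukkarinen and Spohn \cite{LS}, the conditional derivation of Chen and Holmer \cite{CH}, and the analysis of the equilibrium two-point function of lattice fermions by Madsen, Nam, Spohn, and Tran \cite{MNST}. To our knowledge, the low-density limit of an interacting quantum gas has not been proved on any positive kinetic time interval, even in linearized form.

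We prove the linearized limit for all kinetic times. Our starting point is Miller's treatment of the classical Boltzmann hierarchy \cite{Miller}, which builds on Esposito and Pulvirenti \cite{EP}. He centers the hierarchy at equilibrium, uses tensor norms in which every particle contributes dissipation, and absorbs the coupling between levels with geometric weights of time-dependent radius. The hierarchy \eqref{eq:BBGKY} is reversible and has no dissipation. We therefore center \eqref{eq:BBGKY} itself, but apply the weighted energy method to an auxiliary hierarchy of test observables.

\subsection{Main results}

Let $\zeta(g)$ be the normalized fluctuation of the one-particle observable with Weyl symbol $g(\e x,p)$. Theorem~\ref{thm:main} states that
\[
\big\langle\zeta(f)\,\zeta(g)(\tau/\e)\big\rangle\longrightarrow\int f\;e^{\tau(p\cdot\nabla_x+\Lb)}g\;\mu\,dx\,dp\qquad\text{for every }\tau\ge0,
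\]
where $\Lb$ is the linearized collision operator. The cross section in $\Lb$ is exact and includes the exchange term for bosons and fermions. Corollary~\ref{cor:response} gives the same limit for the linear response to a perturbation of the Gibbs state.

Two estimates drive the proof. The first concerns the true centered hierarchy $(u_n)$. Let $Y_n$ be the $L^2$ norm, over the whole time interval $[0,T/\e]$, of the part of $u_n$ in which two particles are close. Stationarity gives only $Y_n=O(\e^{-1/2})$. We prove $Y_n^2\le C_n(1+Y_{n+1})$, so each step down the hierarchy halves the exponent of the loss. Iteration removes the loss altogether (Theorem~\ref{thm:smoothing}).

The second concerns the test observables $(w_n)$. In the limit, their energies $e_n$ and dissipations $d_n$ satisfy
\[
e_{n+1}'+d_{n+1}\le d_n\le\lambda n\,e_n,\qquad n\ge2,
\]
with $\lambda$ independent of the level. The weights $z(\tau)^{-n}$, with $z'=\lambda(1-z)$, give geometric decay in $n$ on every bounded time interval. This is why there is no short-time restriction.

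Several other ingredients come from earlier work. Wick polynomials and cumulant hierarchies are developed in \cite{LM,LP}, and square-summable bounds on time correlations are deduced from static clustering in \cite{LMN}. Invariance of the Gibbs state controls remainders in \cite{LS,BGSS}. The many-body positive commutator is Lavine's \cite{Lavine}, and the estimates for overlapping and disjoint pairs follow Iorio and O'Carroll \cite{IO}. Inserting a damping that the next level cancels is related to the renormalized propagators of \cite{EY} and the replacement lemma of \cite{CET}.

Sections~\ref{sec:setup} and~\ref{sec:results} set up the model and state the theorems. Section~\ref{sec:operators} proves the operator estimates, and Section~\ref{sec:energy} proves the energy inequality and the kinetic limit. Linear response is treated in Section~\ref{sec:response}, and the static cluster bounds in Appendix~\ref{app:cluster}.

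\section{The gas and its equilibrium-centered hierarchy}\label{sec:setup}

For operators, $\|\cdot\|$ is the Hilbert--Schmidt norm and $(X,Y)=\tr X^*Y$. Sobolev norms of operators are those of their kernels, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The symbol $C_n$ denotes a constant bounded by $e^{Cn^2}$, with $C$ independent of $n$, of $\e$, and of the volume.

\subsection{Interaction and Gibbs state}

\begin{assumption}\label{A}
The potential $V\in C_c^\infty(\R^3)$ is real, radial, and nonincreasing in $|x|$. In particular $V\ge0$.
\end{assumption}

The gas occupies the torus $\Lambda=(\R/L\mathbb Z)^3$, with $L$ large. We write $\theta=1,-1,0$ for Bose, Fermi, and Maxwell--Boltzmann statistics. The temperature is one, which is a choice of units, and the fugacity is $\mathfrak z=(2\pi)^{3/2}\e$. The Gibbs density $\varrho$ is proportional to $\bigoplus_n\mathfrak z^ne^{-H_n}$ on the symmetric or antisymmetric Fock space if $\theta=\pm1$, and to $\bigoplus_n\mathfrak z^ne^{-H_n}/n!$ on $\bigoplus_nL^2(\Lambda^n)$ if $\theta=0$. With $H=\bigoplus_nH_n$, put
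\[
\langle A\rangle=\tr\varrho A,\qquad \|A\|_\varrho=\langle A^*A\rangle^{1/2},\qquad A(t)=e^{itH}Ae^{-itH}.
\]
Let $\M=(2\pi)^3\mu(p)$. On $\R^3$ this operator has kernel $e^{-|x-y|^2/2}$.

\subsection{Two-body scattering and the collision operator}

The relative motion of two particles has momentum $k=(p-p_*)/2$ and Hamiltonian $\h=-\Delta+V$ on $L^2(\R^3)$. Since $V\ge0$, there are no eigenvalues and no zero resonance. We use two standard consequences.

First, by \cite{JK} and the $TT^*$ argument,
\begin{equation}\label{eq:JK}
\|\langle x\rangle^{-4}e^{ir\h}\langle x\rangle^{-4}\|_{L^2\to L^2}\le C\langle r\rangle^{-3/2},\qquad
\int_\R\|\langle x\rangle^{-4}e^{ir\h}\psi\|_2^2\,dr\le C\|\psi\|_2^2.
\end{equation}
Second, the wave operators $\Omega_\pm=\text{s-}\lim_{r\to\pm\infty}e^{ir\h}e^{ir\Delta}$ are unitary \cite[Section~XI.6]{RS}. They send the plane waves $\mathrm e_k=e^{ik\cdot x}$ to generalized eigenfunctions $\psi_k^\pm$ that are bounded and continuous in $(x,k)$. For $S=\Omega_+^*\Omega_-$, the momentum kernel of $S-1$ is
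\[
-2\pi i\,(2\pi)^{-3}\delta(|k'|^2-|k|^2)\,\mathcal M(k',k),\qquad \mathcal M(k',k)=(\psi_{k'}^+,V\mathrm e_k).
\]

For $\omega\in\mathbb S^2$, let $k'=|k|\omega$ and $p',p_*'=\frac12(p+p_*)\pm k'$. Define
\begin{gather}
\sigma(k,\omega)=\frac{|\mathcal M(k',k)+\theta\mathcal M(-k',k)|^2}{16\pi^2(1+\theta^2)},\nonumber\\
\Lb g(p)=\int_{\R^3\times\mathbb S^2}|p-p_*|\,\sigma\,\mu(p_*)\big[g(p')+g(p_*')-g(p)-g(p_*)\big]\,d\omega\,dp_*.\label{eq:L}
\end{gather}
Let $\mathsf P$ exchange the two particles and put $\Ss=1+\theta\mathsf P$, so that $\Ss^2=(1+\theta^2)\Ss$. For a real Schwartz function $q$, set
\begin{equation}\label{eq:nu}
\mathfrak t(k)=\int_0^\infty\big(V\mathrm e_k,\Ss e^{ir(\h-|k|^2)}V\mathrm e_k\big)\,dr,\qquad
\nu[q](p)=\int q(p_*)\,\mathfrak t\Big(\frac{p-p_*}2\Big)\frac{dp_*}{(2\pi)^3}.
\end{equation}

\begin{lemma}\label{lem:t}
The functions $\mathfrak t$ and $\nu[q]$ are continuous and vanish at infinity, and $\Re\mathfrak t(k)=|k|\int\sigma\,d\omega\ge0$. Hence $\Lb$ is bounded, self-adjoint, and nonpositive on $L^2(\mu)$.
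\end{lemma}
\begin{proof}
By \eqref{eq:JK}, dominated convergence applies to the integral defining $\mathfrak t$. The modulus of $e^{-is\Delta}V\mathrm e_k$ is a fixed $L^2$ function translated by a distance $2|sk|$. For $s\ne0$ it therefore tends to zero in $L^2_{\rm loc}$ as $|k|\to\infty$. Duhamel's formula gives the same conclusion for $e^{ir\h}V\mathrm e_k$. This proves the first assertion. Next, $2\Re\mathfrak t$ is the same integral taken over $\R$, and expansion in the $\psi_{k'}^+$ evaluates it as $2|k|\int\sigma\,d\omega$. The collision frequency is thus bounded, and the usual pre/post-collisional symmetrization gives the last assertion.
\end{proof}

\subsection{Reduced density matrices and symmetrization}

An $n$-particle operator has a kernel $X(x_1,\dots,x_n;y_1,\dots,y_n)$. We call the $x_j$ its \emph{left slots} and the $y_j$ its \emph{right slots}. For a pair $\pi=\{b,c\}$ of slots, $\varpi_\pi=\varpi_{bc}$ is multiplication of the kernel by $\langle b-c\rangle^{-4}$.

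If $\theta=0$, let $\G_n=S_n$ act by relabeling particles. If $\theta=\pm1$, let $\G_n=S_n\times S_n$ permute left and right slots separately, with signs for fermions. We write $\Sym$ for the average over $\G_n$, call its fixed points symmetric, and put $c_n=(|\G_{n+1}|/|\G_n|)^{1/2}$.

Let $d\Gamma_n(X)$ be the sum of $X$ over all ordered $n$-tuples of distinct particles. The equilibrium reduced density matrices are defined by $\tr\gamma_nX=\langle d\Gamma_n(X)\rangle$, and their truncations by
\begin{equation}\label{eq:partitions}
\gamma_n=\sum_{\text{partitions}}\pm\prod_{\text{blocks}}\gamma^T_{\text{block}}.
\end{equation}
The partitions are those of the $2n$ slots. For $\theta=0$, each block is a union of particles $\{x_j,y_j\}$. For $\theta=\pm1$, each block has equally many left and right slots. Signs occur only for fermions.

\begin{proposition}\label{prop:cluster}
For small $\e$, large $L$, and $|\alpha|\le80$,
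\[
|\partial^\alpha\gamma_n^T|\le C_n\e^ne^{-\operatorname{diam}\{x_1,\dots,y_n\}},\qquad|\partial^\alpha(\gamma_1-\e\M)|\le C\e^2e^{-|x-y|}.
\]
\end{proposition}
The proof is in Appendix~\ref{app:cluster}.

\subsection{The centered decomposition and its evolution}

Let $B$ be a self-adjoint observable with $\langle B\rangle=0$ that conserves the particle number and is bounded by a polynomial in it. The operators defined by $\tr F_n(t)X=\langle B\,d\Gamma_n(X)(t)\rangle$ solve \eqref{eq:BBGKY} weakly. Define symmetric $G_n$ and $u_n$ by
\begin{equation}\label{eq:centering}
F_n=\sum_{l=1}^n\frac{|\G_n|}{|\G_l||\G_{n-l}|}\Sym(G_l\otimes\gamma_{n-l}),\qquad u_n=\e^{-n/2}|\G_n|^{-1/2}G_n.
\end{equation}
For $\theta=0$ this is the decomposition of \cite{EP,Miller}, with the correlated equilibrium $\gamma_{n-l}$ in place of a product of Maxwellians. The system is triangular. Inverting it gives, for symmetric $w$,
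\begin{equation}\label{eq:J}
\tr u_n(t)w=\langle B\,J_n(w)(t)\rangle,
\end{equation}
where $J_n(w)$ is a mean-zero observable independent of $B$, and $J_n(w)^*=J_n(w^*)$. It is the Wick polynomial with leading term $\e^{-n/2}|\G_n|^{-1/2}d\Gamma_n(w)$.

Let $\Phi(p)$ be the real Fourier multiplier with kernel $\theta V(x-y)\M(x,y)$, and let $\Phi_n=\sum_j\Phi(p_j)$.

\begin{lemma}\label{lem:hierarchy}
The centered coefficients satisfy
\begin{equation}\label{eq:hierarchy}
\begin{split}
i\partial_tu_n={}&[H_n+\e\Phi_n,u_n]+\sqrt\e\,c_n\sum_{j\le n}\tr_*[V_{j*},u_{n+1}]\\
&+\sqrt\e\,c_{n-1}\Sym\sum_{j<n}[V_{jn},u_{n-1}\otimes\M]+R_n.
\end{split}
\end{equation}
The remainder has the form
\begin{equation}\label{eq:R}
R_n=\e\sum_\pi\varpi_\pi R_{n,\pi}+\e^{3/2}R_n',\qquad\|R_{n,\pi}\|+\|R_n'\|\le C_n\max_{l\le n}\|(1+H_l^0)u_l\|.
\end{equation}
For $n=1$ the term of order $\e$ in $R_1$ is $\e[X,\M]$, where $X$ is the sum of multiplication by $\int V(\cdot-y)u_1(y;y)\,dy$ and the operator with kernel $\theta V(x-y)u_1(x;y)$.
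\end{lemma}
\begin{proof}
Insert a partition expansion such as \eqref{eq:partitions} into \eqref{eq:BBGKY}. An internal interaction touches two slots. A trace term touches $x_*$, $y_*$, and one slot of particle $j$. Merging the touched blocks reproduces the Leibniz rule for the time derivative of the expansion. By induction on $n$, the truncations of any solution of \eqref{eq:BBGKY} therefore satisfy the equation that retains exactly the terms in which every block is touched. By \eqref{eq:centering}, the solution $\gamma+\alpha F$ has truncations $\gamma^T+\alpha G+O(\alpha^2)$. So $G_n$ obeys that equation with one factor $G_l$ in each term, and all other factors static.

Suppose the static factors have $2k$ slots in total. After rescaling, an internal term has size $\e^{k/2}$, since $l+k=n$. A trace term has size $\e^{(k+1)/2}$, since $l+k=n+1$. The terms with $k=0$ and the internal terms with $k=1$ are displayed in \eqref{eq:hierarchy}, up to replacing $\gamma_1$ by $\e\M$. The other internal terms contain a factor $V$ between two slots, so they fit \eqref{eq:R}.

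Consider a trace term with $k=1$. If both slots of $\gamma_1$ are touched, we obtain either a constant, which cancels in the commutator, or the exchange term $\e\Phi_n$. Otherwise $\gamma_1$ ties an untouched slot to the touched slot of particle $j$, which supplies the weight $\varpi_\pi$. For $n=1$ these terms give $\e[X,\M]$. Trace terms with $k\ge2$ are $O(\e^{3/2})$.

In every remainder term, each static factor is attached to the interaction and decays exponentially away from it. The factor $u_l$ is at worst restricted to $x_*=y_*$. Cauchy--Schwarz in the traced variable and the embedding $H^2(\R^3)\subset L^\infty$ in $x_*$ give the bounds in \eqref{eq:R}.
\end{proof}

\section{Fluctuation fields and precise main results}\label{sec:results}

For a function $g$ on $\R^3\times\R^3$, let $\Op g$ be $\e^{3/2}$ times the Weyl quantization of $g(\e x,p)$. For $n$-particle operators and $m\in\{\M,1\}$, put
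\[
(X,Y)_m=\tr(X^*Y\,m^{\otimes n}),\qquad\|X\|_m^2=(X,X)_m.
\]
Then $\|\Op g\|=(2\pi)^{-3/2}\|g\|_{L^2}$, and $\|\Op g\|_\M\to\|g\|_{L^2(\mu\,dx\,dp)}$ as $\e\to0$, for every $g\in L^2$. If $g\in C_c^\infty$, the kernel of $\Op g$ is Schwartz, and we periodize it to obtain an operator on $L^2(\Lambda)$. The fluctuation field is
\[
\zeta(g)=J_1(\Op g)=\e^{-1/2}\big(d\Gamma_1(\Op g)-\langle d\Gamma_1(\Op g)\rangle\big).
\]

\begin{theorem}\label{thm:main}
Let Assumption~\ref{A} hold and let $\theta\in\{0,\pm1\}$. For all real $f,g\in C_c^\infty(\R^6)$ and every $T<\infty$,
\[
\lim_{\e\to0}\ \limsup_{L\to\infty}\ \sup_{0\le\tau\le T}\left|\big\langle\zeta(f)\,\zeta(g)(\tau/\e)\big\rangle-\int f\;e^{\tau(p\cdot\nabla_x+\Lb)}g\;\mu\,dx\,dp\right|=0.
\]
\end{theorem}

From now on $f,g,T$ are fixed, $t_*=T/\e$, and $\|\cdot\|_{L^2_t}$ is the $L^2(0,t_*)$ norm of the Hilbert--Schmidt norm. In \eqref{eq:J} we take the time average
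\[
B=\int_\R e^{-\pi s^2}\zeta(f)(s)\,ds.
\]

\begin{proposition}\label{prop:limit}
For small $\e$ we have $\limsup_{L\to\infty}\|B-\zeta(f)\|_\varrho\le C\e^{1/4}$. Every sequence $L\to\infty$ has a subsequence along which the $u_n$ converge locally uniformly to a solution of \eqref{eq:hierarchy}--\eqref{eq:R} on $\R^3$. For all $t$ and all symmetric $w$, this solution satisfies
\begin{align}
\|u_n(t)\|_{H^{40}}&\le C_n,\label{eq:sobolev}\\
|\tr u_n(t)w|^2&\le C\|w\|_\M^2+C_n\|w\|\Big(\e\|w\|+\sum_{i<k}\|\varpi_{y_iy_k}w\|\Big),\label{eq:sharp}\\
|\tr u_n(0)w-\delta_{n1}(\Op f,w)_\M|&\le C_n\e^{1/4}\|w\|.\label{eq:initial}
\end{align}
The constant $C$ in \eqref{eq:sharp} does not depend on $n$.
\end{proposition}

For such a solution and $n\ge2$, define
\[
\mathcal Y_n(t)=\big\|\varpi_{x_1x_2}\big(u_n(t)(1+H_n)^8\big)\big\|+\big\|\varpi_{y_1y_2}\big((1+H_n)^8u_n(t)\big)\big\|,\qquad Y_n=\|\mathcal Y_n\|_{L^2(0,t_*)}.
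\]

\begin{theorem}\label{thm:smoothing}
The solutions of Proposition~\ref{prop:limit} satisfy $Y_n\le C_n$ for every $n\ge2$, uniformly in $\e$.
\end{theorem}

\section{Static and dispersive operator estimates}\label{sec:operators}

\subsection{Bounds from stationarity}

\begin{lemma}\label{lem:gram}
For symmetric smooth $w,w'$,
\begin{gather*}
\|J_n(w(1+H_n^0)^{20})\|_\varrho\le C_n\|w\|,\\
\|J_n(w)\|_\varrho^2\le\|w\|_\M^2+C_n\|w\|\Big(\e\|w\|+\sum_{i<k}\|\varpi_{y_iy_k}w\|\Big),\\
|\langle J_1(w')^*J_n(w)\rangle-\delta_{n1}(w',w)_\M|\le C_n\sqrt\e\,\|w'\|\|w\|.
\end{gather*}
\end{lemma}
\begin{proof}
The generating series of the $d\Gamma_n$ is $\prod_i(1+\phi_i)$ if $\theta=0$, where $\phi$ is a one-particle operator. If $\theta=\pm1$ it is $e^{a^*(\eta)}e^{a(\eta)}$, with Grassmann sources for fermions. Its expectation is $e^{\mathcal K}$, where $\mathcal K$ generates the $\gamma_n^T$. Dividing it by $e^{\mathcal K}$ gives the generating series of the unnormalized $J_n$. The expectation of a product of two such quotients is
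\[
e^{\mathcal K(\phi'+\phi+\phi'\phi)-\mathcal K(\phi')-\mathcal K(\phi)}\qquad\text{or}\qquad e^{(\eta',\eta)+\mathcal K(\eta'+\eta)-\mathcal K(\eta')-\mathcal K(\eta)}.
\]
Consequently $\langle J_{n'}(w')^*J_n(w)\rangle$ is a sum of at most $C_{n+n'}$ terms of the following form. Some number $l$ of left slots of $w$ are identified with left slots of $w'$. The remaining slots are distributed among factors $\gamma^T$, and each factor contains slots of both kernels.

By Proposition~\ref{prop:cluster} and Schur's test, each factor is a bounded operator from $L^2$ of its $w$-slots to $L^2$ of its $w'$-slots. The term is therefore at most $C_{n+n'}\e^{(n+n')/2-l}\|w'\|\|w\|$, where $l\le\min(n,n')$. This proves the third estimate. All right slots belong to factors $\gamma^T$, so derivatives in these slots can be moved onto the factors. This proves the first.

For $l=n=n'$ and $w'=w$, the terms containing only factors $\gamma_1$ sum to $\tr(w^*w(\gamma_1/\e)^{\otimes n})$. Every other such term has a factor containing two right slots of $w$, which absorbs $\varpi_{y_iy_k}^{-1}$. This proves the second estimate.
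\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
For large $L$, Lemma~\ref{lem:gram} gives $\|B\|_\varrho\le\|\zeta(f)\|_\varrho\le C$. By \eqref{eq:J} and stationarity,
\[
|\tr u_n(t)w|\le C\|J_n(w)\|_\varrho.
\]
This yields \eqref{eq:sharp} and $\|(1+H_n^0)^{20}u_n\|\le C_n$. The KMS identity gives $\langle BA\rangle=\langle A\widetilde B\rangle$, where $\widetilde B=\int e^{-\pi(s-i)^2}\zeta(f)(s)\,ds$. Hence also $|\tr u_n(t)w|\le C\|J_n(w^*)\|_\varrho$, which bounds $u_n(1+H_n^0)^{20}$. Together these prove \eqref{eq:sobolev}.

The one-sided bound on $(1+H_n^0)^{20}u_n$ remains true when $B$ is replaced by $\zeta(f)$. Test the corresponding equation \eqref{eq:hierarchy}, with $n=1$, against $\Op f$. Since $i[H_1,\Op f]=\e\Op(p\cdot\nabla_xf)$, the derivative of $\langle\zeta(f)\zeta(f)(s)\rangle$ is $O(\sqrt\e)$. Thus
\begin{equation}\label{eq:slow}
\|\zeta(f)(s)-\zeta(f)\|_\varrho^2\le C\sqrt\e\,|s|.
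\end{equation}
This bounds $B-\zeta(f)$, and \eqref{eq:initial} follows from Lemma~\ref{lem:gram}.

Finally, the $u_n$ are bounded in $H^{40}$ and Lipschitz in time with values in $L^2$. We extract a diagonal subsequence along which they converge locally uniformly in time, with values in $H^{39}_{\rm loc}$, and along which the $\gamma_n^T$ converge locally uniformly. Because $V$ has compact support, every term of \eqref{eq:hierarchy} passes to the limit. The bounds pass to the limit for Schwartz kernels $w$ and extend by density.
\end{proof}

From here to the end of Section~\ref{sec:energy} we work on $\R^3$.

\subsection{The uniform collision bound}

Fix $\chi_0\in C_c^\infty(\R^3)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on the unit ball. Let $\chi=\chi_0(p/K)$ with $K\ge1$. Then
\begin{equation}\label{eq:trace}
\|\tr_*[V_{j*},u_{n+1}]\|\le C_n\mathcal Y_{n+1},\qquad\big\|\tr_*\big((1-\chi_*)[V_{j*},u_{n+1}]\big)\big\|\le C_nK^{-14}\mathcal Y_{n+1}.
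\end{equation}
Indeed, for the term $V_{j*}u_{n+1}$ we move $1-\chi_*$ to the right by cyclicity. We then apply the embedding $H^{16}\subset L^\infty$ in $y_*$ and Cauchy--Schwarz in $x_*$. The graph norm of $(1+H_{n+1})^8$ controls $H^{16}$ with a constant polynomial in $n$. The other term is treated in the same way, with the sides exchanged.

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
Let $\rho(x)=\langle x\rangle$, $\phi=\sum_{i<k}\rho(x_i-x_k)$, and $\mathcal A=i[H_n,\phi]$. Then
\[
i[H_n,\mathcal A]=-\nabla\cdot(\nabla^2\phi)\nabla-\tfrac14\Delta^2\phi-\sum_{i<j}\nabla V(x_i-x_j)\cdot\sum_{k=1}^n\big(\nabla\rho(x_i-x_k)-\nabla\rho(x_j-x_k)\big).
\]
The first term is nonnegative because $\rho$ is convex. So is the last, because $\nabla\rho$ is monotone and $-\nabla V(x)$ is a nonnegative multiple of $x$. Since $\Delta^2\rho=-15\langle x\rangle^{-7}$ in three dimensions,
\begin{equation}\label{eq:morawetz}
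i[H_n,\mathcal A]\ge15\sum_{i<k}\langle x_i-x_k\rangle^{-7}.
\end{equation}

The map $\mathcal QX=\mathcal AX(1+H_n)^{16}$ is a symmetric differential operator of order $33$ on kernels, with smooth bounded coefficients. Write \eqref{eq:hierarchy} as $\partial_tu_n=-i[H_n,u_n]+Z$, and put $v=u_n(1+H_n)^8$. Then
\[
\frac d{dt}(u_n,\mathcal Qu_n)=(v,i[H_n,\mathcal A]v)+2\Re(\mathcal Qu_n,Z).
\]
By \eqref{eq:sobolev}, $\|\mathcal Qu_n\|\le C_n$. The three parts of $Z$ contribute as follows.
\begin{itemize}
\item The terms $\e[\Phi_n,u_n]$ and $R_n$ contribute at most $C_n\e$.
\item The term containing $u_{n+1}$ contributes at most $C_n\sqrt\e\,\mathcal Y_{n+1}$, by \eqref{eq:trace}.
\item In the term containing $u_{n-1}$ we move $\mathcal Q$ onto $Z$. The result has norm at most $C_n\sqrt\e$ and is supported where two slots on the same side are within the range of $V$. It contributes at most $C_n\sqrt\e\,\mathcal Y_n$.
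\end{itemize}
Integrate over $[0,t_*]$, use \eqref{eq:morawetz}, and repeat with the sides exchanged. Since $\e t_*=T$, we obtain $Y_n^2\le C_n(1+Y_n+Y_{n+1})$. Therefore
\[
\log(1+Y_n)\le Cn^2+\tfrac12\log(1+Y_{n+1}).
\]
By \eqref{eq:sobolev}, $Y_{n+l}\le C_{n+l}\e^{-1/2}$, so $2^{-l}\log(1+Y_{n+l})\to0$ as $l\to\infty$ at fixed $\e$. Iteration gives $\log(1+Y_n)\le C\sum_{l\ge0}2^{-l}(n+l)^2\le C'n^2$.
\end{proof}

\subsection{Dispersion after a collision}

Fix a level $n\ge1$ and one of its slots $a$. Adding particle $*=n+1$ creates the slots $x_*,y_*$. Let $a^*$ be the new slot on the same side as $a$, and put $\mathcal T_a=\{a,x_*,y_*\}$. The \emph{parent} of $x_*$ and of $y_*$ is $a$. Every other slot is its own parent.

Let $\V_a$ multiply kernels by $V(a-a^*)$ if $a$ is a left slot, and by $-V(a-a^*)$ otherwise. Thus $[V_{j*},X]=(\V_{x_j}+\V_{y_j})X$. Let $\Ss_a$ be $\Ss$ acting on the slots $a,a^*$. Define
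\begin{gather*}
\T X=[H^0,X],\qquad U(r)=e^{ir\T},\qquad U_a(r)=e^{ir(\T+\W_a)},\qquad E_aw=i\V_a(w\otimes\chi),\\
\W_a=\V_{x_1}+\V_{y_1}\quad(n=1),\qquad\W_a=\V_a\quad(n\ge2).
\end{gather*}
For each pair $\pi\subset\mathcal T_a$, the map $\varpi_\pi^{-1}E_a$ has norm at most $CK^{3/2}$ between Hilbert--Schmidt spaces.

\begin{lemma}\label{lem:dispersion}
If the pair $\pi$ meets $\mathcal T_a$, then for $r,r'\ge0$,
\begin{equation}\label{eq:decay}
\|\varpi_\pi U(r')U_a(r)E_aw\|\le CK^{3/2}\langle r+r'\rangle^{-3/2}\|w\|.
\end{equation}
Let $\varphi_\ell=\chi_0(\cdot/\ell)$ with $\ell\ge1$. If the slots $b,c$ have parents $b',c'$, then for $0\le r\le R$,
\begin{equation}\label{eq:parents}
\big\|\varphi_\ell(b-c)U_a(r)E_aw-U_a(r)E_a\big(\varphi_\ell(b'-c')w\big)\big\|\le C(n,K,R)\,\ell^{-1}\|w\|_{H^1}.
\end{equation}
\end{lemma}
\begin{proof}
The evolutions of the left and right slots commute. Consider one side, and treat the slots of the other side as parameters. The free evolution satisfies
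\begin{equation}\label{eq:IO}
\|\varpi_\pi e^{isH^0}\varpi_{\pi'}\|_{L^2\to L^2}\le C\langle s\rangle^{-3/2}
\end{equation}
whenever $\pi$ and $\pi'$ have exactly one common slot and it lies on the evolving side. To see this, note that the evolution of any other slot commutes with one of the two weights, and use the $L^1\to L^\infty$ estimate in the common slot. The bound also holds when $\pi=\pi'$ lies on the evolving side, by passing to the relative coordinate.

Suppose now that a pair $\pi_0$ on the evolving side interacts during the time $r$. Apply Duhamel's formula twice, so that the interacting propagator occurs only between two factors $V$. Then \eqref{eq:JK} and \eqref{eq:IO} bound the difference from the free propagator by $C\langle r+r'\rangle^{-3/2}$ between any two weights whose pairs meet $\pi_0$.

To prove \eqref{eq:decay}, let $a$ be a left slot; the other case is symmetric. If $\pi$ meets $\{a,x_*\}$, extract $\varpi_{ax_*}$ from $E_a$. The right evolution commutes with this weight, and the preceding bounds apply on the left. Otherwise $y_*\in\pi$, and we extract $\varpi_{x_*y_*}$. The evolution of $\{a,x_*\}$ then commutes with $\varpi_\pi$, and that of the other left slots commutes with $\varpi_{x_*y_*}$. The preceding bounds apply on the right.

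For \eqref{eq:parents}, the commutator of $\varphi_\ell(b-c)$ with $\T+\W_a$ is $O(\ell^{-1})$ from $H^1$ to $L^2$, and $U_a(r)$ and $E_a$ are bounded on $H^1$. Moreover $(\varphi_\ell(b-c)-\varphi_\ell(b'-c'))E_a=O(\ell^{-1})$, because $E_a$ localizes the new slots near $a$.
\end{proof}

\section{Energy inequality and proof of the kinetic limit}\label{sec:energy}

\subsection{The hierarchy of test observables}

Fix $\delta>0$. Since $\Lb$ is bounded, $C_c^\infty$ is a core for the generator $p\cdot\nabla_x+\Lb$ of a contraction semigroup on $L^2(\mu\,dx\,dp)$. Hence there is a continuous piecewise linear curve $\tilde g:[0,T]\to C_c^\infty$ such that, in the norm of this space,
\begin{equation}\label{eq:gtilde}
\tilde g(0)=g,\qquad\int_0^T\|(\partial_\tau-p\cdot\nabla_x-\Lb)\tilde g\|\,d\tau\le\delta,\qquad\|\tilde g(\tau)-e^{\tau(p\cdot\nabla_x+\Lb)}g\|\le\delta.
\end{equation}

The construction has three more parameters, a number $A\ge1$ and integers $N>M\ge2$. In passing from level $n$ to level $n+1$ we use the cutoff $\chi=\chi_{n+1}$ at scale $K_{n+1}$, where
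\begin{equation}\label{eq:K}
K_n=\exp\big(A(9/8)^n\big),\qquad\text{so that}\qquad\prod_{l\le n}K_l^{3/2}\le K_{n+1}^{12}.
\end{equation}
By Lemma~\ref{lem:t}, we can choose functions $\nu_n$, each a constant plus a Schwartz function, with
\begin{equation}\label{eq:nun}
|\nu_n+i\Phi-\nu[\M\chi_{n+1}]|\le K_{n+1}^{-14},\qquad\Re\nu_n\ge\Re\nu[\M\chi_{n+1}].
\end{equation}
For a function $\nu$, let $\nu^{(a)}X$ mean $\nu(p_j)X$ if $a=x_j$, and $X\bar\nu(p_j)$ if $a=y_j$. The damping at level $n$ is
\[
\Sigma_n=\kappa_n+\sum_a\nu_n^{(a)}.
\]
Here $\kappa_n=0$ for $n\le M$. The numbers $\kappa_n>0$ for $n>M$ are chosen in Proposition~\ref{prop:tail} and do not depend on $\e$. Set $w_1(t)=\Op\tilde g(\e t)$ and, for $1\le n<N$,
\begin{equation}\label{eq:w}
y_a(t)=\sqrt\e\int_0^te^{-\e r\Sigma_{n+1}}U_a(r)E_aw_n(t-r)\,dr,\qquad w_{n+1}=c_n\Sym\sum_ay_a.
\end{equation}
The sum runs over the $2n$ slots of level $n$.

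In this section the symbols $\lesssim$, $O(\cdot)$, and $o(1)$ refer to $\e\to0$ with all these choices fixed. The constants $C,C_n$ may depend on $\tilde g$, but not on $A,M,N$ or on the damping.

\begin{lemma}\label{lem:basic}
Uniformly on $[0,t_*]$, we have $\|y_a\|_{H^2}\lesssim1$ and $\|\partial_ty_a\|+\|\T y_a\|\lesssim\sqrt\e$. The same bounds hold for the $w_n$. Moreover,
\begin{equation}\label{eq:y}
\partial_ty_a=(i\T-\e\Sigma_{n+1})y_a+S_a,\qquad S_a=\sqrt\e\,E_aw_n+i\W_ay_a+\sum_\pi\varpi_\pi O(\e),
\end{equation}
where $\pi$ runs over the pairs that interact in $\W_a$.
\end{lemma}
\begin{proof}
The operator $\Sigma_{n+1}$ commutes with $U$ and with derivatives, and it is bounded on every polynomially weighted $L^2$ space. Since $\e r\le T$, expanding the exponential in a power series lets us replace $e^{-\e r\Sigma_{n+1}}$ by a bounded scalar function of $r$ in all upper bounds. We use this again in the next lemma.

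The dual of the second estimate in \eqref{eq:JK} gives $\|y_a(t)\|\lesssim\sqrt\e\,\|w_n\|_{L^2_t}\lesssim\sup\|w_n\|$. For the $H^2$ bound, first apply the left or the right Hamiltonian that generates $U_a$. This leaves the source supported where $a$ and $a^*$ are close. Differentiating \eqref{eq:w} gives $\|\partial_ty_a\|\lesssim\sqrt\e+\sup\|\partial_tw_n\|$. Both bounds now follow by induction on $n$.

Differentiating instead after the substitution $r\mapsto t-r$ gives \eqref{eq:y}, with last term
\[
i\sqrt\e\int_0^t[e^{-\e r\Sigma_{n+1}},\W_a]\,U_a(r)E_aw_n(t-r)\,dr.
\]
This has the stated form, by \eqref{eq:decay} and $e^{-\e r\Sigma_{n+1}}-1=O(\e r)$. Finally $\|S_a\|\lesssim\sqrt\e$ by \eqref{eq:decay}, so \eqref{eq:y} bounds $\T y_a$.
\end{proof}

\subsection{Absence of recollisions}

\begin{lemma}\label{lem:recollision}
For $R\ge1$, put $y_a^R(t)=\sqrt\e\int_0^RU_a(r)E_aU(-r)w_n(t)\,dr$. For $n\ge1$ and every pair $\pi$,
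\begin{equation}\label{eq:recent}
\|\varpi_\pi y_a\|_{L^2_t}\lesssim1,\qquad\limsup_{\e\to0}\|\varpi_\pi(y_a-y_a^R)\|_{L^2_t}\lesssim R^{-1/2}.
\end{equation}
For $n\ge2$ and every real Schwartz function $q$, we also have
\begin{gather}
\|\varpi_\pi y_a\|_{L^2_t}\to0\quad\text{unless }\pi\subset\mathcal T_a,\label{eq:separate}\\
\lim_{\ell\to\infty}\limsup_{\e\to0}\|(1-\varphi_\ell(x_*-y_*))\varpi_{aa^*}y_a\|_{L^2_t}=0,\label{eq:tight}\\
\|\varpi_{aa^*}\varpi_{x_*y_*}(c_nw_{n+1}-\Ss_ay_a)\|_{L^2_t}\to0,\label{eq:local}\\
\big\|\tr_*\big(q(p_*)\,i\V_a\Ss_ay_a\big)+\sqrt\e\,\nu[q\chi_{n+1}]^{(a)}w_n\big\|_{L^2_t}\to0.\label{eq:replace}
\end{gather}
\end{lemma}
\begin{proof}
We first show that the slots of $w_n$ are moving apart. Define
\[
\mathcal O_n=\sup_{\pi,\ s\le t_*}\Big(\int_s^{t_*}\|\varpi_\pi U(t-s)w_n(s)\|^2\,dt\Big)^{1/2}.
\]
We claim that $\mathcal O_n\to0$ for $n\ge2$.

If $\pi$ meets $\mathcal T_a$, then \eqref{eq:decay} gives $\|\varpi_\pi U(t-s)y_a(s)\|\lesssim\sqrt\e\,\langle t-s\rangle^{-1/2}$. Its $L^2$ norm in $t$ is $O(|\e\log\e|^{1/2})$.

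If $\pi$ is disjoint from $\mathcal T_a$, then $n\ge2$. The slots of $\pi$ evolve freely, and operators on them commute with $E_a$ and with the evolution of the other slots. For a test function $X(t)$ and $s'\le s\le t$, this gives
\begin{multline*}
\big|\big(X(t),\varpi_\pi U(t-s)U_a(s-s')E_aw_n(s')\big)\big|\\
\lesssim\|\varpi_{aa^*}U_a(s'-s)U(s-t)X(t)\|\;\|\varpi_\pi U(t-s')w_n(s')\|.
\end{multline*}
Integrate in $(s',t)$, with $s$ either fixed or equal to $t$. By \eqref{eq:JK} in the variable $s'$, the first factor has $L^2$ norm at most $C\|X\|_{L^2_t}$. The second has $L^2$ norm at most $t_*^{1/2}\mathcal O_n$. After multiplication by $\sqrt\e$, the contribution of any range of $s'$ is therefore $\lesssim\mathcal O_n\|X\|_{L^2_t}$.

Taking $s$ fixed, we get $\mathcal O_2\to0$ and $\mathcal O_{n+1}\lesssim o(1)+\mathcal O_n$ for $n\ge2$. This proves the claim. Taking $s=t$, and using \eqref{eq:decay} for the pairs that meet $\mathcal T_a$, we get the first part of \eqref{eq:recent}. The same estimates show that the range $r>R$ in \eqref{eq:w} contributes $O(R^{-1/2})+o(1)$. For $r\le R\le t$, Lemma~\ref{lem:basic} gives
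\[
e^{-\e r\Sigma_{n+1}}=1+O(\e R),\qquad w_n(t-r)=U(-r)w_n(t)+O(\sqrt\e R).
\]
Times $t<R$ contribute $o(1)$. This proves \eqref{eq:recent}.

Now let $n\ge2$. By \eqref{eq:recent} at the preceding level, $\sqrt\e\,\|\varpi_{b'c'}U(-r)w_n\|_{L^2_t}\to0$ for any distinct slots $b',c'$, uniformly for $r\le R$. If $\pi=\{b,c\}\not\subset\mathcal T_a$, the parents of $b$ and $c$ are distinct. Since $\varpi_{bc}\le\varphi_\ell(b-c)+\ell^{-4}$, estimate \eqref{eq:parents} gives $\|\varpi_\pi y_a^R\|_{L^2_t}\to0$, on letting first $\e\to0$ and then $\ell\to\infty$. With \eqref{eq:recent} this proves \eqref{eq:separate}. The slots $x_*,y_*$ have the same parent and $\varphi_\ell(0)=1$, so \eqref{eq:parents} and \eqref{eq:recent} also give \eqref{eq:tight}.

For \eqref{eq:local}, write
\[
c_nw_{n+1}=|\G_n|^{-1}\sum_{\varsigma\in\G_{n+1}}\sum_{a'}\varsigma y_{a'}.
\]
By \eqref{eq:separate}, only terms with $\varsigma\mathcal T_{a'}=\mathcal T_a$ survive. Those with $\varsigma\in\G_n$ number $|\G_n|$, and each equals $y_a$ because $w_n$ is symmetric. For $\theta=0$ there are no others. For $\theta=\pm1$ the others are their images under the exchange of $a$ and $a^*$. The total is $\Ss_ay_a$.

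Finally, the map $X\mapsto\tr_*(q(p_*)\V_aX)$ is a bounded operator composed with $\varpi_{aa^*}\varpi_{x_*y_*}$. So in \eqref{eq:replace} we may replace $y_a$ by $y_a^R$ and then let $R\to\infty$. For $a=x_j$ the result is
\[
-\sqrt\e\int_0^R\tr_*\Big((q\chi_{n+1})(p_*)\,V_{j*}\,\Ss\, e^{ir(H^0+V_{j*})}V_{j*}e^{-irH^0}\Big)dr\;w_n.
\]
The partial trace is a translation-invariant operator on particle $j$. Evaluating it on plane waves gives \eqref{eq:nu}. Right slots are treated by taking adjoints.
\end{proof}

\subsection{Identification of the collision operator}

The two slots of $w_1$ stay close to each other. At this level the gain terms survive as well as the loss term. Let $\Lb^\chi$ be defined by \eqref{eq:L} with $g(p)+g(p_*)$ replaced by $g(p)\chi(p_*)+\chi(p)g(p_*)$, both before and after the collision, where $\chi=\chi_2$.

\begin{lemma}\label{lem:first}
As $\e\to0$,
\[
\big\|c_1\tr_2\big(\M_2\,i[V_{12},w_2(t)]\big)-\sqrt\e\,\Op\big(\Lb^\chi\tilde g(\e t)\big)\big\|_{L^2_t}\to0.
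\]
\end{lemma}
\begin{proof}
For all three statistics, $c_1^2\Sym X=\Ss(X+\mathsf PX\mathsf P)$. By \eqref{eq:recent}, the first term may therefore be replaced by $\sqrt\e\int_0^\infty\mathcal C_rU(-r)w_1(t)\,dr$, where
\[
\mathcal C_rw=\tr_2\Big(\M_2\,\Ss\,i\big[V_{12},e^{irH_2}\,i[V_{12},w\otimes\chi+\chi\otimes w]\,e^{-irH_2}\big]\Big).
\]
By \eqref{eq:decay}, $\mathcal C_r$ has norm $O(\langle r\rangle^{-3/2})$.

The map $\mathcal C_rU(-r)$ commutes with translations. It thus acts on each spatial Fourier mode $\xi$ of the Weyl symbol by an operator on $L^2(dp)$. This operator is strongly continuous in $\xi$. To check this, expand $e^{\pm irH_2}$ in Dyson series and each $V$ in Fourier modes. The partial trace fixes one momentum transfer and integrates one momentum against $\M$. What remains is an absolutely convergent series of integrals of momentum shifts, with coefficients continuous in $\xi$.

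The symbol of $w_1$ is concentrated on $\xi=O(\e)$. By Plancherel and dominated convergence, it suffices to show that $\int_0^\infty\mathcal C_rg\,dr=\Lb^\chi g$ for real multipliers $g(p)\in C_c^\infty$.

Test against $\mu\phi$ with real $\phi\in C_c^\infty(\R^3)$. Put
\[
F=\M_1\M_2(\phi_1+\phi_2),\qquad G=g_1\chi(p_2)+\chi(p_1)g_2,
\]
where $\phi_j=\phi(p_j)$ and $g_j=g(p_j)$. At fixed total momentum $P$, these are even Schwartz functions of $k$. Write $\dot F=i[V,F]=i[\h,F]$ and $\dot G(r)=e^{ir\h}\dot Ge^{-ir\h}$. Taking traces in the relative coordinate, we have
\begin{equation}\label{eq:GK}
\int\mu\phi\,\mathcal C_rg\,dp=-\frac12\int\tr\big(\Ss\dot F\dot G(r)\big)\frac{dP}{(2\pi)^3}.
\end{equation}
The trace is real. It is also even in $r$, because the antiunitary map $\psi(x)\mapsto\overline{\psi(-x)}$ commutes with $\h,\Ss,F,G$.

Since $\dot G(r)$ is the derivative of $e^{ir\h}Ge^{-ir\h}$, we have in the weak sense
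\[
\Omega_+^*\int_\R\dot G(r)\,dr\;\Omega_-=GS-SG.
\]
Comparing kernels gives
\[
(\psi_{k'}^+,\dot G\psi_k^-)=-i\big(G(k')-G(k)\big)\mathcal M(k',k)\qquad\text{for }|k'|=|k|,
\]
and likewise for $F$. The operators $\dot F,\dot G$ have Schwartz kernels, so their matrix elements are continuous and rapidly decreasing. Expanding the trace in the two families of eigenfunctions and using $\Ss^2=(1+\theta^2)\Ss$, we find
\[
\int_0^\infty\tr\big(\Ss\dot F\dot G(r)\big)dr=\pi\iint\delta(|k'|^2-|k|^2)\,16\pi^2\sigma\,\Delta F\,\Delta G\,\frac{dk\,dk'}{(2\pi)^6},
\]
where $\Delta F=F(k')-F(k)$. The product $\M_1\M_2$ is conserved in the collision, and $dP\,dk=dp\,dp_*$. Hence the integral of \eqref{eq:GK} over $r>0$ equals
\[
-\frac14\int|p-p_*|\,\sigma\,\mu(p)\mu(p_*)\,\Delta(\phi_1+\phi_2)\,\Delta G\,d\omega\,dp\,dp_*=\int\mu\phi\,\Lb^\chi g\,dp.\qedhere
\]
\end{proof}

\subsection{Levelwise energy balance}

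For $m\in\{\M,1\}$ and $n\ge2$, define the following functions of $\tau=\e t$:
\[
e_n=\|w_n\|_m^2,\qquad d_n=2\Re(w_n,\Sigma_nw_n)_m,\qquad I_n=2\Re\sum_a\big(w_n,\nu[m\chi_{n+1}^2]^{(a)}w_n\big)_m.
\]

\begin{lemma}\label{lem:energy}
There is a function $I_1\le CK_2^3+o(1)$ such that, for $1\le n<N$ and uniformly in $\tau\le T$,
\begin{equation}\label{eq:energy}
e_{n+1}(\tau)+\int_0^\tau d_{n+1}=\int_0^\tau I_n+o(1).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:y}, the left side equals $2\Re\sum_a\int_0^t(c_nw_{n+1},S_a)_m$. Multiplication by $m^{\otimes(n+1)}$ is bounded on weighted spaces, so the localization of $S_a$ can be transferred to $w_{n+1}$.

Let $n=1$. By \eqref{eq:decay} and $e^{-\e r\Sigma_2}-1=O(\e r)$, we have $\|\varpi_\pi y_a(t)\|\le CK_2^{3/2}\sqrt\e+O(\e)$ for every $\pi$. This gives the bound on $I_1$.

Let $n\ge2$. By \eqref{eq:y} and \eqref{eq:tight}, $S_a$ is the sum of $\varpi_{aa^*}\varpi_{x_*y_*}$ times a function bounded in $L^2_t$, and $\varpi_{aa^*}$ times a function whose $L^2_t$ norm is arbitrarily small in the limit. By \eqref{eq:recent} and \eqref{eq:local}, we may therefore replace $c_nw_{n+1}$ by $\Ss_ay_a$.

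If $a$ is a left slot, then $\Ss_a\V_a$ is self-adjoint for $(\cdot,\cdot)_m$, so $\Re(\Ss_ay_a,i\V_ay_a)_m=0$. The remaining term is
\[
(\Ss_ay_a,\sqrt\e\,E_aw_n)_m=-\sqrt\e\,\Big(\tr_*\big((m\chi_{n+1})(p_*)\,i\V_a\Ss_ay_a\big),w_n\Big)_m.
\]
By \eqref{eq:replace}, it produces the summand $a$ of $I_n$.

If $a$ is a right slot, the same calculation applies to the inner product $\tr(X^*m^{\otimes}Y)$, which has the weight on the left. With either position of the weight, \eqref{eq:y} gives
\[
2\Re\int_0^t(\Ss_ay_a,S_a)_m=(\Ss_ay_a(t),y_a(t))_m+2\e\Re\int_0^t(\Ss_ay_a,\Sigma_{n+1}y_a)_m.
\]
The tensor power $m^{\otimes}$ is a Lipschitz function of $H^0$, so $\|[m^{\otimes},X]\|\lesssim\|\T X\|$. By Lemma~\ref{lem:basic}, moving the weight changes this expression, and also $I_n$, by $O(\sqrt\e)$.
\end{proof}

\subsection{Geometric weights with a moving radius}

Put
\[
\mathfrak a_n=\limsup_{\e\to0}\sup_{t\le t_*}\|w_n(t)\|_\M,\qquad\mathfrak b_n=\limsup_{\e\to0}\sup_{t\le t_*}\|w_n(t)\|.
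\]

\begin{proposition}\label{prop:tail}
For every $A$, one can choose $M$ and $(\kappa_n)_{n>M}$, independently of $N$, so that $\sum_{M<n\le N}\kappa_n\mathfrak a_n\le\delta$ for all $N$. With this choice, $\mathfrak b_n\le C_nK_{n+1}^{12}$, and $e^{CN^2}\mathfrak b_N\to0$ as $N\to\infty$ for every $C$.
\end{proposition}
\begin{proof}
By \eqref{eq:energy}, $e_n$ differs by a uniform $o(1)$ from the Lipschitz function $\tilde e_n(\tau)=\int_0^\tau(I_{n-1}-d_n)$.

Take first $m=\M$. By Lemma~\ref{lem:t} and \eqref{eq:nun}, there is a constant $\lambda$, depending only on $V$, such that
\begin{equation}\label{eq:flux}
0\le I_n\le d_n-2\kappa_ne_n\le\lambda n\,e_n,\qquad n\ge2.
\end{equation}
Let $z(\tau)=1-\frac12e^{-\lambda\tau}$. Then $z'/z=\lambda(z^{-1}-1)$, and so
\[
\frac d{d\tau}\sum_{n=2}^Mz^{-n}\tilde e_n\le z^{-2}I_1+\sum_{n=2}^Mz^{-n}\Big[(z^{-1}-1)d_n-n\frac{z'}z\tilde e_n\Big]\le CK_2^3+o(1).
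\]
Hence $\mathfrak a_M\le\alpha_M:=CK_2^{3/2}z(T)^{M/2}$, with $z(T)<1$.

For $n\ge M$, set
\[
\alpha_{n+1}=\alpha_n^{5/4},\qquad\kappa_{n+1}=\alpha_n^{-1}.
\]
Choose $M$ so large that $\alpha_M<1$, that $\lambda n\,\alpha_n^{1/2}\le1$ for all $n\ge M$, and that $\sum_{n\ge M}\alpha_n^{1/4}\le\delta$. By \eqref{eq:flux},
\[
\tilde e_{n+1}'\le-2\kappa_{n+1}\tilde e_{n+1}+\lambda n\,e_n+o(1),\qquad\text{so}\qquad\mathfrak a_{n+1}^2\le\lambda n\,\mathfrak a_n^2/\kappa_{n+1}.
\]
Induction gives $\mathfrak a_n\le\alpha_n$ for $n\ge M$. Thus $\kappa_{n+1}\mathfrak a_{n+1}\le\alpha_n^{1/4}$, which proves the first assertion.

Now take $m=1$. Then $I_n\le CnK_{n+1}^3e_n$ and $d_n\ge2\kappa_ne_n$. It follows that $\mathfrak b_2^2\le CK_2^3$ and
\[
\mathfrak b_{n+1}^2\le CnK_{n+1}^3\,\mathfrak b_n^2\,\min(T,\kappa_{n+1}^{-1}).
\]
By \eqref{eq:K}, $\mathfrak b_n\le C_nK_{n+1}^{12}$ and $\mathfrak b_N\le C_NK_{N+1}^{12}\kappa_N^{-1/2}$. Since $\log\kappa_N$ is a positive multiple of $(5/4)^N$, while $\log K_N=A(9/8)^N$, the last assertion follows.
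\end{proof}

\subsection{Duality and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $\e$, choose a sequence $L\to\infty$ that realizes the upper limit in the theorem, and apply Proposition~\ref{prop:limit}. Up to $O(\e^{1/4})$, the correlation converges along the subsequence to $\tr u_1(t)w_1(0)$, uniformly for $t\le t_*$. All estimates below are uniform in the choice of subsequence and in $t$.

Since $w_n(0)=0$ for $n\ge2$,
\begin{equation}\label{eq:duality}
\sum_{n=1}^N\tr u_n(0)w_n(t)-\tr u_1(t)w_1(0)=\int_0^t\frac d{ds}\sum_{n=1}^N\tr u_n(t-s)w_n(s)\,ds.
\end{equation}
By \eqref{eq:initial}, the first sum is $\int f\,\tilde g(\e t)\,\mu\,dx\,dp+o(1)$. By \eqref{eq:hierarchy}, the integrand on the right is
\[
\sum_{n=1}^N\tr u_n\mathcal E_n+i\sum_{n=1}^N\tr R_nw_n+i\sqrt\e\,c_N\sum_{j\le N}\tr\big(w_N\tr_*[V_{j*},u_{N+1}]\big),
\]
where $w_{N+1}=0$ and
\begin{align*}
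\mathcal E_n={}&\partial_sw_n-i[H_n+\e\Phi_n,w_n]-\sqrt\e\,c_{n-1}\Sym\sum_{j<n}i[V_{jn},w_{n-1}\otimes1]\\
&-\sqrt\e\,c_n\sum_{j\le n}\tr_*\big(\M_*\,i[V_{j*},w_{n+1}]\big).
\end{align*}
The pairing with $w_{n-1}\otimes1$ is defined by \eqref{eq:trace}. We estimate the time integrals as $\e\to0$. By \eqref{eq:sobolev}, any part of $\mathcal E_n$ whose $L^2_t$ norm is $o(\sqrt\e)$ is negligible.

\emph{The first level.} The commutator of $w_1$ with a Schwartz multiplier is $O(\e)$ in every Sobolev norm. This disposes of $\Phi$ and, by the last assertion of Lemma~\ref{lem:hierarchy}, of $R_1$. By Lemma~\ref{lem:first}, $\mathcal E_1$ equals $\e\Op(\partial_\tau-p\cdot\nabla_x-\Lb^\chi)\tilde g$ up to a negligible term. By \eqref{eq:sharp} and \eqref{eq:gtilde}, its limiting contribution is at most
\[
C_f\,\delta+C_f\int_0^T\|(\Lb-\Lb^\chi)\tilde g\|_{L^2(\mu)}\,d\tau,
\]
where $C_f$ does not depend on $\tilde g$. The integral tends to zero as $A\to\infty$, because the collision frequency is bounded.

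\emph{The static remainders.} For $n\ge2$, \eqref{eq:R} and \eqref{eq:recent} give $\int_0^t|\tr R_nw_n|\,ds\lesssim\sqrt\e$.

For the remaining terms, insert \eqref{eq:y} into $\mathcal E_n$ for $2\le n\le N$.

\emph{Recollisions.} The terms $i\W_ay_a$ cancel the corresponding part of $i[H_n,w_n]$. The interactions of all other pairs are $o(1)$ in $L^2_t$ by \eqref{eq:separate}, and there are no such pairs when $n=2$. Together with the last term of \eqref{eq:y}, they form a finite sum of terms $\varpi_\pi X_\pi$, where both slots of $\pi$ are on the same side and $\|X_\pi\|_{L^2_t}\to0$. Each contributes at most $Y_n\|X_\pi\|_{L^2_t}$, which tends to zero by Theorem~\ref{thm:smoothing}.

\emph{Momentum cutoffs.} The sources $\sqrt\e\,E_aw_{n-1}$ cancel the term containing $w_{n-1}\otimes1$, except for the part containing $1-\chi_n$. By \eqref{eq:trace} and Theorem~\ref{thm:smoothing}, that part contributes at most $C_nK_n^{-14}\mathfrak b_{n-1}$.

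\emph{Damping.} For $n<N$, \eqref{eq:local} and \eqref{eq:replace} show that the last term of $\mathcal E_n$ equals $\e\sum_a\nu[\M\chi_{n+1}]^{(a)}w_n$ up to a negligible term. By \eqref{eq:nun}, adding it to $-\e\Sigma_nw_n-i\e[\Phi_n,w_n]$ leaves $-\e\kappa_nw_n$ and an error that contributes at most $C_nK_{n+1}^{-14}\mathfrak b_n$. For every $n\le N$, the term $\e\kappa_nw_n$ contributes at most $C_fT\kappa_n\mathfrak a_n$, by \eqref{eq:sharp} and \eqref{eq:recent}. Here it is essential that the leading constant in \eqref{eq:sharp} is independent of $n$.

\emph{The last level.} At level $N$, the terms containing $\nu_N$ and $\Phi_N$ are not cancelled, and neither is the coupling to $u_{N+1}$. By \eqref{eq:sobolev}, \eqref{eq:trace}, and Theorem~\ref{thm:smoothing}, they contribute at most $C_N\mathfrak b_N$.

Combining these estimates with Proposition~\ref{prop:tail}, the upper limit of the absolute value of \eqref{eq:duality} is at most
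\[
C_f(1+T)\delta+C_f\int_0^T\|(\Lb-\Lb^\chi)\tilde g\|_{L^2(\mu)}\,d\tau+\sum_{n\ge2}C_nK_n^{-2}+C_N\mathfrak b_N.
\]
The series tends to zero as $A\to\infty$, by \eqref{eq:K}. First choose $A$ so that the two middle terms are less than $\delta$. Then choose $M$ by Proposition~\ref{prop:tail}. Finally choose $N$ so that the last term is less than $\delta$. Since $\delta$ was arbitrary, \eqref{eq:gtilde} completes the proof.
\end{proof}

\section{Consequence for linear response}\label{sec:response}

Let $\varrho_\alpha$ be the state proportional to $\exp(\log\varrho+\alpha\zeta(f))$, which is defined for small real $\alpha$ at fixed $\e$ and $L$. It is a local equilibrium perturbed on the scale of the mean free path. To first order in $\alpha$, its one-particle Wigner function follows the linearized Boltzmann equation.

\begin{corollary}\label{cor:response}
Under the hypotheses of Theorem~\ref{thm:main}, let $f_\tau$ solve $\partial_\tau f_\tau+p\cdot\nabla_xf_\tau=\Lb f_\tau$ with $f_0=f$. Then
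\[
\lim_{\e\to0}\limsup_{L\to\infty}\sup_{0\le\tau\le T}\left|\frac d{d\alpha}\Big|_{\alpha=0}\tr\big(\varrho_\alpha\,\zeta(g)(\tau/\e)\big)-\int f_\tau\,g\,\mu\,dx\,dp\right|=0.
\]
\end{corollary}
\begin{proof}
Use a joint eigenbasis of $H$ and the particle number, with energies $E_i$ and Gibbs weights $\varrho_i$. Put $X=\zeta(f)$ and $Z=\zeta(g)(\tau/\e)$. The derivative is $\sum_{i,j}\ell_{ij}X_{ij}Z_{ji}$, where $\ell_{ij}$ is the logarithmic mean of $\varrho_i$ and $\varrho_j$. Within a particle-number sector,
\[
|\ell_{ij}-\varrho_i|\le(\varrho_i+\varrho_j)\min(1,|E_i-E_j|).
\]
Also $\min(1,E^2)\le C\int_0^1|e^{isE}-1|^2ds$. By Cauchy--Schwarz, the derivative therefore differs from $\langle XZ\rangle$ by at most
\[
C\|Z\|_\varrho\Big(\int_0^1\|X(s)-X\|_\varrho^2\,ds\Big)^{1/2}.
\]
This is $O(\e^{1/4})$ by \eqref{eq:slow}, and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
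\section{Cluster bounds for the Gibbs state}\label{app:cluster}

We use Ginibre's representation \cite{Ginibre}. For paths $\omega,\omega'$ in $\Lambda$ of integer durations $j,j'$, set
\[
\mathcal U(\omega,\omega')=\sum_{l=0}^{j-1}\sum_{l'=0}^{j'-1}\int_0^1V\big(\omega(l+s)-\omega'(l'+s)\big)\,ds\ge0.
\]
Let $\mathcal U(\omega)\ge0$ be the corresponding sum over $l<l'$ within one path. With $\mathbf W_{xy}^j$ the unnormalized Brownian bridge measure, define the measures on open paths and on loops by
\[
\mathbf m_{xy}=\sum_{j\ge1}\theta^{j-1}\mathfrak z^je^{-\mathcal U(\omega)}\mathbf W^j_{xy},\qquad\mathbf m=\int_\Lambda j(\omega)^{-1}\mathbf m_{xx}\,dx,
\]
where $0^0=1$. The Mayer expansion of the resulting gas of paths \cite{Ginibre,Ueltschi} is
\begin{equation}\label{eq:mayer}
\gamma_n^T=\sum_{\varsigma\in S_n}\theta^{\varsigma}\sum_{l\ge0}\frac1{l!}\int\prod_{i=1}^n\mathbf m_{x_iy_{\varsigma(i)}}(d\omega_i)\prod_{i=n+1}^{n+l}\mathbf m(d\omega_i)\ \Psi,\qquad\Psi=\sum_{\mathcal G}\prod_{e\in\mathcal G}\mathsf f_e.
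\end{equation}
It is valid for $\mathfrak z$ small enough that the series converges absolutely. Here $\mathcal G$ runs over connected graphs on the $n+l$ paths, and $\mathsf f_e=e^{-\mathcal U_e}-1$. The factor $\theta^\varsigma$ is $1$, the sign of $\varsigma$, or the indicator of the identity, according as $\theta=1,-1,0$. For arbitrary edge weights in $[-1,0]$, Penrose's inequality \cite{Penrose} states that $|\Psi|\le\sum_{\rm trees}\prod_e|\mathsf f_e|$.

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
Lift each open path to $\R^3$ and write it as a straight segment plus a bridge from $0$ to $0$. Derivatives in the endpoints then fall on a Gaussian prefactor, on $e^{-\mathcal U(\omega)}$, or on edge weights. Let $\widetilde{\mathcal U}_e$ be $\mathcal U_e$ with $V$ replaced by a multiple of the indicator of a ball that dominates $V$ and its first $80$ derivatives. Then
\[
|\mathsf f_e|\le\widetilde{\mathcal U}_e\le Cjj',\qquad|\partial^\alpha\mathsf f_e|\le C(jj')^{80}\,\widetilde{\mathcal U}_e.
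\]

The function $\Psi$ is affine in each $\mathsf f_e$. Differentiate it with respect to the weights of a set $\mathcal G_0$ of edges. The result is a product of factors $1+\mathsf f_e\in[0,1]$ times the connected-graph sum on the components of $\mathcal G_0$. The weight between two components is $\prod(1+\mathsf f_e)-1$. It lies in $[-1,0]$ and is bounded in absolute value by $\sum|\mathsf f_e|$. Apply Penrose's inequality to this sum, and complete each tree by a fixed spanning forest of $\mathcal G_0$. If $J$ is the total duration of the paths, we obtain
\[
|\partial^\alpha\Psi|\le CJ^C\sum_{\rm trees}\prod_e\widetilde{\mathcal U}_e\le C\,2^J\sum_{\rm trees}\prod_e\widetilde{\mathcal U}_e.
\]

On the support of a tree term, the diameter of the set of endpoints is at most $\sum_i(\operatorname{diam}\omega_i+C)$. Gaussian estimates give $\int e^{2\operatorname{diam}\omega}\,d\mathbf W_{xy}^j\le C^j$ for the lifted paths, uniformly in $x,y$ and $L\ge1$. This absorbs both the exponential of the diameter and the derivatives of the Gaussian prefactors.

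Root the tree at $\omega_1$ and work inward from the leaves. For a loop, integration over its base point turns the edge to its parent into $Cjj'$. For an open path, bound that edge by $Cjj'$ directly. A vertex of degree $d$ thus receives a factor $j^d\le d!\,e^j$, and the sum over its duration is at most $C\e\,d!$. Cayley's formula for prescribed degrees gives $\sum_{\rm trees}\prod_id_i!\le(n+l)!\,C^{n+l}$. Consequently, for small $\e$,
\[
e^{\operatorname{diam}\{x_1,\dots,y_n\}}|\partial^\alpha\gamma_n^T|\le n!\sum_{l\ge0}\frac{(n+l)!}{l!}(C\e)^{n+l}\le(n!)^2(C'\e)^n.
\]
This also proves the absolute convergence of \eqref{eq:mayer}. For $n=1$, the term with $l=0$ and $j=1$ is $\e\M$, and every other term contains at least two powers of $\e$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BLLS} H. van Beijeren, O. E. Lanford III, J. L. Lebowitz, H. Spohn, Equilibrium time correlation functions in the low-density limit, \emph{J. Stat. Phys.} 22 (1980).
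\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, Some considerations on the derivation of the nonlinear quantum Boltzmann equation II: the low density regime, \emph{J. Stat. Phys.} 124 (2006).
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{CET} G. Cannizzaro, D. Erhard, F. Toninelli, Weak coupling limit of the anisotropic KPZ equation, \emph{Duke Math. J.} 172 (2023).
\bibitem{CH} X. Chen, J. Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics, arXiv:2312.08239.
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{Dumcke} R. D\"umcke, The low density limit for an $N$-level system interacting with a free Bose or Fermi gas, \emph{Comm. Math. Phys.} 97 (1985).
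\bibitem{EE} D. Eng, L. Erd\H os, The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation, \emph{Rev. Math. Phys.} 17 (2005).
\bibitem{EY} L. Erd\H os, H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{EP} R. Esposito, M. Pulvirenti, Statistical solutions of the Boltzmann equation near the equilibrium, \emph{Transport Theory Statist. Phys.} 18 (1989).
\bibitem{Ginibre} J. Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.
\bibitem{IO} R. J. Iorio, M. O'Carroll, Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials, \emph{Comm. Math. Phys.} 27 (1972).
\bibitem{JK} A. Jensen, T. Kato, Spectral properties of Schr\"odinger operators and time-decay of the wave functions, \emph{Duke Math. J.} 46 (1979).
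\bibitem{Lanford} O. E. Lanford III, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975.
\bibitem{Lavine} R. Lavine, Completeness of the wave operators in the repulsive $N$-body problem, \emph{J. Math. Phys.} 14 (1973).
\bibitem{LM} J. Lukkarinen, M. Marcozzi, Wick polynomials and time-evolution of cumulants, \emph{J. Math. Phys.} 57 (2016).
\bibitem{LMN} J. Lukkarinen, M. Marcozzi, A. Nota, Summability of connected correlation functions of coupled lattice fields, \emph{J. Stat. Phys.} 171 (2018).
\bibitem{LP} J. Lukkarinen, S. Pirnes, Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators, arXiv:2610.31374.
\bibitem{LS} J. Lukkarinen, H. Spohn, Not to normal order -- notes on the kinetic limit for weakly interacting quantum fluids, \emph{J. Stat. Phys.} 134 (2009).
\bibitem{MNST} P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.
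\bibitem{Miller} J. K. Miller, On convergence to equilibrium for the Boltzmann hierarchy, arXiv preprint, October 2026.
\bibitem{Penrose} O. Penrose, Convergence of fugacity expansions for classical systems, in \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.
\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.
\bibitem{UU} E. A. Uehling, G. E. Uhlenbeck, Transport phenomena in Einstein--Bose and Fermi--Dirac gases I, \emph{Phys. Rev.} 43 (1933).
\bibitem{Ueltschi} D. Ueltschi, Cluster expansions and correlation functions, \emph{Mosc. Math. J.} 4 (2004).
\end{thebibliography}

\end{document}
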